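\documentclass{article}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\hK}{\widehat K}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A holomorphic extension criterion for nonconvex domains in $\C^n$ via tangent lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the complex lines tangent to an arbitrary closed real hypersurface $S\subset\C^n$ test the tangential Cauchy--Riemann equations for continuous functions on the boundary of an arbitrary bounded $C^2$ domain, away from a hull of $S$ contained in its convex hull. In particular, the Globevnik--Stout problem has a positive answer as soon as one of the two nested domains is convex.
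\end{abstract}

\section*{Introduction}

A continuous function $f$ on the boundary of a bounded domain $D\subset\C^n$, $n\geq2$, can be tested for holomorphy in two ways: by the tangential Cauchy--Riemann equations, or by asking that it extend holomorphically into sections of $D$ by complex lines. If all lines are used, the two tests agree, by results of Agranovsky and Val'skii \cite{AV} and of Stout \cite{St}. Nagel and Rudin \cite{NR} found that in the ball the lines tangent to one smaller concentric sphere are enough. Globevnik and Stout \cite{GS} conjectured that the same holds for any two nested convex domains; see \cite[Conjecture 1]{Di2}. Agranovsky states the problem for a closed hypersurface in a strictly convex domain \cite[Section 1.1]{Ag1}, and for two arbitrary nested domains \cite{Ag2}.

Dinh \cite{Di1} treated $C^1$ functions when the sections are far from being real-analytic. Baracco, Tumanov and Zampieri \cite{BTZ} proved the analogue for Kobayashi extremal discs, which gives the conjecture when $D$ is a ball and the inner domain is strictly convex. Agranovsky \cite{Ag1} dealt with strictly convex pairs when both boundaries and the function are real-analytic.

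The present paper concerns continuous functions and pairs which need not be convex, or even nested. Let $D\subset\C^n$ be a bounded open set with $C^2$ boundary. Let $K$ be the closure of a nonempty bounded open set with $C^2$ boundary $S$, in any position with respect to $D$. We call a complex hyperplane {\em free} if it can be moved continuously, without ever meeting $K$, until it misses $\overline D$.

\begin{theorem}\label{thm:main}
Assume that $f\in C(bD)$ extends holomorphically along every complex line tangent to $S$. Then $f$ is CR near every point of $bD$ which lies on a free hyperplane.
\end{theorem}

Every point outside the convex hull of $S$ lies on a free hyperplane. The Hartogs--Bochner theorem therefore gives the following.

\begin{corollary}\label{cor}
In the situation of Theorem~\ref{thm:main}, assume that $bD$ is connected and that one of the following holds:
\begin{enumerate}
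\item[(i)] $D$ is convex, and $S$ is any closed $C^2$ hypersurface in $D$;
\item[(ii)] $D$ is arbitrary, and $K$ is convex and contained in $D$;
\item[(iii)] more generally, $bD$ does not meet the convex hull of $S$.
\end{enumerate}
Then $f$ extends to a function continuous on $\overline D$ and holomorphic in $D$.
\end{corollary}

The original conjecture is the intersection of (i) and (ii), and (iii) allows $S$ to lie outside $D$. Theorem~\ref{thm:main} also applies to pairs in which neither set is convex, such as the solid tori of Example~\ref{ex:tori}. It does not cover every nested pair: we prove nothing at points of $bD$ which lie on no free hyperplane (see Remark~\ref{rem:sharp}).

Our strategy resembles that of the sphericity criterion of Bertrand, Della Sala and Lamel \cite{BDL}. There, an unknown weight on a family of closed curves has two multiples, with ratio essentially $\bar z$, which both satisfy the moment conditions, and playing the two systems against each other leaves an obstruction. Here the weight $B$ measures the failure of $f$ to be CR. On suitable lines, with coordinate $t$, we obtain holomorphic extensions of $B$, of $(\bar t-\bar\tau)B$ and of $B/(\bar t-\bar\tau)$, and we show that these are incompatible unless $B=0$. Our sections need not be small, so exact identities take the place of the asymptotic expansion in \cite{BDL}. They come from a Cauchy integral over the tangent lines through a point. Integrals of this kind were used by Tumanov \cite{Tu} for circles, following an argument of Lewy. The use of the Radon transform in this subject goes back to \cite{St,GS}, and analyticity of the sections already appears as the critical case in \cite{Di1}.

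Section~\ref{sec:prelim} collects the geometric facts we need. In Section~\ref{sec:cauchy} we derive the equations satisfied by the Cauchy integral, and in Section~\ref{sec:proof} we prove a more precise form of the theorem in $\C^2$ and pass to higher dimensions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Extension along lines}

We say that $f$ {\em extends holomorphically along} a complex line $L$ if there is a function $F_L$, continuous on $\overline{L\cap D}$ and holomorphic on $L\cap D$, which equals $f$ on the boundary of $L\cap D$ in $L$. In that case $|F_L|\leq\max|f|$. When $L$ is transverse to $bD$, the existence of $F_L$ is equivalent to the {\em moment conditions}
\[
\int_{b(L\cap D)} f\,h\,dt=0\quad\text{for all $h$ holomorphic near }\overline{L\cap D}.
\]
Let $\alpha=f\,\db 1_D$, a $(0,1)$-form whose coefficients are measures on $bD$. The function $f$ is {\em CR} on an open set if $\db\alpha=0$ there. By the Hartogs--Bochner theorem \cite{Ky}, if $bD$ is connected, every continuous CR function on $bD$ extends to a function continuous on $\overline D$ and holomorphic in $D$.

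Until Section~\ref{sub:higher} we assume that $n=2$ and that $K$ is connected, so that its interior $K^\circ$ is connected as well. We write $p=(z,w)$ and
\[
\alpha=\alpha_1\,d\bar z+\alpha_2\,d\bar w,\qquad \db\alpha=T\,d\bar z\wedge d\bar w,\qquad T=\partial_{\bar z}\alpha_2-\partial_{\bar w}\alpha_1 .
\]

\subsection{Free lines}

We regard lines as points of the dual projective plane, with the Fubini--Study distance. The lines at distance less than $r$ from the line at infinity are those which miss the closed ball of radius $\cot r$ about the origin. Let $\cN$ be the open set of free lines. It is the union of those components of $\{L: L\cap K=\emptyset\}$ which contain a line missing $\overline D$. We denote its indicator function by $\nu$, and we set
\[
\hK=\C^2\setminus\bigcup_{L\in\cN}L .
\]
This set is compact and lies between $K$ and its convex hull. Its complement is connected, since it is a union of lines and contains the complement of a ball. A line which meets $K^\circ$ does not belong to $\overline\cN$.

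We identify the lines through a point $p$ with $\PP^1$, and we write $\cN_p\subset\PP^1$ for the open set of free ones. It is empty exactly when $p\in\hK$.

\begin{example}\label{ex:tori}
Let $K=\{(|z|-1)^2+|w|^2\leq r^2\}$ and $D=\{(|z|-1)^2+|w|^2<R^2\}$, where $\sqrt2\,r<R<1$. At a point $(z_0,w_0)\in bD$ we have $|w_0|>r$ or $||z_0|-1|>r$. In the first case the line $\{w=w_0\}$ is free. In the second case $\{z=z_0\}$ is free, as it can be moved to $\{z=0\}$ or far away. Thus $bD\cap\hK=\emptyset$, although $bD$ meets the convex hull of $K$.
\end{example}

\begin{lemma}\label{lem:length}
The lines in $b\cN$ are tangent to $S$, and $\nu$ has bounded variation. There is a constant $C$ such that
\begin{equation}\label{eq:length}
\length(b\cN_p\cap\Delta)\leq Cr
\end{equation}
for all $p\in\overline D$ and all discs $\Delta\subset\PP^1$ of radius $r$. Moreover, $\length(b\cN_p)\to0$ as $\dist(p,K)\to0$.
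\end{lemma}

\begin{proof}
A line in $b\cN$ meets $K$ but not $K^\circ$, so it is the complex tangent line of $S$ at some point. Hence $b\cN$ is contained in a $C^1$ image of $S$ and has finite $3$-dimensional measure. This implies that $\nu$ has bounded variation \cite[Proposition 3.62]{AFP}.

The set $K$ is a union of closed balls of a fixed radius $r_0$. The lines through $p$ which meet such a ball form a closed disc in $\PP^1$, or all of $\PP^1$. Consequently the compact set $K_p$ of lines through $p$ which meet $K$ is a union of closed discs of a radius $r_1>0$ independent of $p\in\overline D$. Since $\cN_p$ is a union of components of $\PP^1\setminus K_p$, we have $b\cN_p\subset bK_p$.

Each point of $bK_p$ lies on the boundary of one of these discs and in the interior of none. Work in a coordinate disc much smaller than $r_1$. Sort the points of $bK_p$ into a fixed number of classes, in each of which the inner normals of the discs are within $\pi/8$ of a fixed direction. The chord joining two points of one class makes an angle of at least $\pi/4$ with this direction. So each class lies on a Lipschitz graph, and \eqref{eq:length} follows.

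Finally, if $p$ is close to $K$, it is close to one of the balls of radius $r_0$. The lines through $p$ which miss that ball form a small disc containing $\cN_p$, and we apply \eqref{eq:length} again.
\end{proof}

In particular $\cN_p$ has finite perimeter. Integrals over $b\cN_p$ will always be taken over its boundary current, which has mass at most $\length(b\cN_p)$. If $\cN_p$ is bounded in an affine coordinate $a$ and $\nu_p$ is its indicator function, this means that
\begin{equation}\label{eq:current}
\frac1{2\pi i}\int_{b\cN_p}\psi\,d\bar a=\frac1\pi\int\psi\;d(\partial_a\nu_p).
\end{equation}

We have no control over the shape of $\hK$. The next lemma provides lines on which this does not matter.

\begin{lemma}\label{lem:good}
Let $p_0\in bD\setminus\hK$ and let $V$ be a neighborhood of $p_0$. There is a nonempty open set $\mathcal V$ of lines such that every $L\in\mathcal V$ meets $K^\circ$, satisfies $L\cap\hK=L\cap K$, and crosses $bD$ transversally at a point of $V$ depending continuously on $L$.
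\end{lemma}

\begin{proof}
The open set $\cN_{p_0}$ is neither empty nor dense in $\PP^1$, so its boundary is infinite. Only one line through $p_0$ is tangent to $bD$ there, so we can choose $L_1\in b\cN_{p_0}$ transverse to $bD$ at $p_0$. Take $L_2\in\cN$ very close to $L_1$, and let $L_0\in b\cN$ be a point of $b\cN$ nearest to $L_2$. Then $L_0$ is also close to $L_1$, so it crosses $bD$ transversally in $V$.

Make a unitary change of homogeneous coordinates which sends $L_2$ to infinity. In the new affine coordinates there is a closed ball $Q$ such that all lines missing $Q$ are free and $L_0$ is tangent to $bQ$. Hence $\hK\subset Q$. Since $L_0$ meets $K$, we get $L_0\cap\hK=\{y\}$ with $y\in S\cap bQ$.

As $K\subset Q$, the hypersurface $S$ is strongly convex near $y$, and its real tangent hyperplanes at points near $y$ support all of $K$. Thus every $p\notin K$ near $y$ lies on a real hyperplane which has $K$ strictly on one side. The complex line through $p$ in this hyperplane can be translated off $Q$ without meeting $K$, so it is free. Therefore $\hK=K$ near $y$.

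Lines close to $L_0$ meet $\hK$ only near $y$. We let $\mathcal V$ consist of those which meet $K^\circ$.
\end{proof}

\subsection{A support theorem}

Helgason's theorem \cite[Chapter I, Theorem 2.6]{He} says that a compactly supported continuous function on $\R^m$, whose integrals over the real hyperplanes missing a closed ball vanish, is zero outside that ball. We need a version for connected families of complex lines. Statements of this type are well known, see \cite{BQ} for real hyperplanes, and we include the reduction.

\begin{lemma}\label{lem:support}
Let $R$ be a distribution supported in $\overline D$. Assume that $\langle R,\varphi\rangle=0$ whenever $\varphi$ is smooth, is constant on each line of a family of all lines with one direction, and is supported in the union of the free lines of this family. Then $R$ is supported in $\hK$.
\end{lemma}

\begin{proof}
Let $L$ be a free line, and join it within $\cN$ to a line missing $\overline D$. Let $R_\epsilon$ be a standard mollification of $R$. By compactness of the path, there is $r>0$ such that, for all small $\epsilon$, the function $R_\epsilon$ has integral zero over every line within distance $r$ of the path. Also, the last line of the path misses the support of $R_\epsilon$.

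The function $\rho=(1+|p|^2)^2R_\epsilon$ is smooth on $\PP^2$. Its integral over a line, with respect to Fubini--Study area, is a positive multiple of the Euclidean integral of $R_\epsilon$. This formulation is invariant under unitary changes of homogeneous coordinates.

Suppose that a line $L'$ of the path misses the support of $\rho$, and send $L'$ to infinity. In the new coordinates $(1+|p|^2)^{-2}\rho$ has compact support, and it has integral zero over every complex line missing the closed ball of radius $\cot r$. A real hyperplane missing this ball is foliated by such lines. By Helgason's theorem the support lies in the ball, so all lines at distance less than $r$ from $L'$ miss it. After finitely many steps along the path we reach $L$. Thus $R_\epsilon$ vanishes on a neighborhood of $L$ independent of $\epsilon$, and so does $R$.
\end{proof}

\section{The Cauchy integral over the tangent lines}\label{sec:cauchy}

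In this section we assume that $f$ extends holomorphically along every line in $b\cN$. For $p\in L\in b\cN$ we put $F(p,L)=F_L(p)$ if $p\in D$, and $F(p,L)=0$ otherwise. We fix a continuous extension of $f$ to $\C^2$, still called $f$.

\subsection{The moment equations}

\begin{lemma}\label{lem:boundary}
The function $F$ is bounded and Borel measurable, and
\[
\int_{b\cN_p}|F(p,\cdot)-f(p)|\,ds\longrightarrow0\quad\text{uniformly as }p\in D,\ \dist(p,bD)\to0 .
\]
\end{lemma}

\begin{proof}
The function $F_L$ solves the Dirichlet problem on $L\cap D$ with data $f$. For smooth data, the generalized solution is given in terms of the Green function of $L\cap D$, which is lower semicontinuous in all variables, $L$ included. Uniform approximation of $f$ then shows that $F$ is Borel.

Let $\delta=\dist(p,bD)$, and fix $\eta>0$. Suppose that $L$ makes an angle of at least $\eta$ with the complex tangent line at the point of $bD$ nearest to $p$. Then $L\setminus\overline D$ contains a segment $\{p+sv: C_\eta\delta\leq s\leq c_\eta\}$ with $|v|=1$. Let $r\leq c_\eta$. By Beurling's estimate \cite{GM}, the part of $b(L\cap D)$ at distance more than $r$ from $p$ has harmonic measure $O_\eta(\sqrt{\delta/r})$ at $p$. Hence $F(p,L)-f(p)\to0$ uniformly for such lines. By \eqref{eq:length}, the remaining lines of $b\cN_p$ have length $O(\eta)$.
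\end{proof}

We call coordinates {\em adapted} to an open set $V\subset\C^2$ if they are obtained from the original ones by a translation and an element of $SL(2,\C)$, and if the vertical lines through $\overline V$ meet $K^\circ$. Every point has a small ball $V$ around it with adapted coordinates, and the origin can be chosen freely. The lines of $\overline\cN$ which meet $V$ then have the form $w=az+b$ with $a$ bounded. Let $h=h(a,b)$ be smooth near those lines of $b\cN$ which meet $V$. For $p\in V$ we define
\[
\Lambda[h](p)=\frac1{2\pi i}\int_{b\cN_p}F\,h\,d\bar a,\qquad \lambda[h](p)=\frac1{2\pi i}\int_{b\cN_p}h\,d\bar a,
\]
where $b=w-az$. The next lemma is the only place where we use the moment conditions on $f$, apart from the maximum principle and the boundary behavior above.

\begin{lemma}\label{lem:system}
If $\lambda[h]$ and $\lambda[\bar ah]$ are constant on $V$, then in the sense of distributions
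\begin{equation}\label{eq:system}
\partial_{\bar z}\Lambda[h]+\partial_{\bar w}\Lambda[\bar ah]=\lambda[h]\,\alpha_1+\lambda[\bar ah]\,\alpha_2\quad\text{on }V.
\end{equation}
\end{lemma}

\begin{proof}
On the set of pairs $(p,L)$ with $p\in L$ we can use either $(z,w,a)$ or $(z,a,b)$ as coordinates, and the change preserves volume. The field $\partial_a$ in the first system is $\partial_a-z\partial_b$ in the second. The field $\partial_{\bar z}$ in the second system is $\bar X_a=\partial_{\bar z}+\bar a\,\partial_{\bar w}$ in the first. Using \eqref{eq:current} and integrating by parts, we get for a test function $\psi$
\begin{equation}\label{eq:fubini}
\int_V\Bigl(\frac1{2i}\int_{b\cN_p}\psi\,d\bar a\Bigr)dV(p)=\int\Bigl(\int\psi\,dA(z)\Bigr)d(\partial_a\nu)-\int\Bigl(\int z\psi\,dA(z)\Bigr)d(\partial_b\nu).
\end{equation}
On the right, the inner integrals are over a line, and $\partial_a\nu$, $\partial_b\nu$ are measures on $b\cN$. By Lemma~\ref{lem:length} both sides are given by Radon measures, so \eqref{eq:fubini} holds for bounded Borel functions $\psi$ with compact support.

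Let $\varphi\in C_c^\infty(V)$. Choose $\theta_\delta\in C_c^\infty(D)$ equal to $1$ at distance more than $\delta$ from $bD$, with $0\leq\theta_\delta\leq1$ and $|\nabla\theta_\delta|\leq C/\delta$. Apply \eqref{eq:fubini} to $\psi=Fh\,\bar X_a(\theta_\delta\varphi)$. On each line of $b\cN$ the functions $Fh$ and $zFh$ are holomorphic in $D$, so the right side vanishes. We obtain
\[
\int\theta_\delta\bigl(\Lambda[h]\varphi_{\bar z}+\Lambda[\bar ah]\varphi_{\bar w}\bigr)dV=-\int\varphi\,\bigl(\Lambda[h]\,\partial_{\bar z}\theta_\delta+\Lambda[\bar ah]\,\partial_{\bar w}\theta_\delta\bigr)dV .
\]
Since $\int|\nabla\theta_\delta|\,dV$ is bounded, Lemma~\ref{lem:boundary} lets us replace $\Lambda$ by $f\lambda$ on the right, with an error tending to $0$. As $\delta\to0$ we have $f\,\db\theta_\delta\to\alpha$ weakly, and \eqref{eq:system} follows.
\end{proof}

\subsection{A bianalytic function on the sections}

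For $e\in\C^2\setminus\{0\}$ we write $\bar X_e=\bar e_1\partial_{\bar z}+\bar e_2\partial_{\bar w}$. Whenever the line $p+\C e$ is not in $b\cN$, we set
\begin{equation}\label{eq:G}
G(p,e)=\frac1{2\pi i}\int_{[v]\in b\cN_p}F(p,p+\C v)\;\overline{\left(\frac{\det(v,dv)}{\det(e,v)^2}\right)} .
\end{equation}
This is the derivative of the Cauchy integral of $F(p,\cdot)$. It is locally bounded, antiholomorphic and homogeneous of degree $-2$ in $e$, and it vanishes unless $p\in D\setminus\hK$. Like $T$, it is unaffected by translations and by $SL(2,\C)$. In adapted coordinates,
\[
G(p,e)=\Lambda\bigl[(\bar e_2-\bar a\bar e_1)^{-2}\bigr](p).
\]

\begin{lemma}\label{lem:bianalytic}
If $p_0\notin\hK$ and the line $p_0+\C e$ meets $K^\circ$, then $\bar X_e^2\,G(\cdot,e)=T$ near $p_0$.
\end{lemma}

\begin{proof}
Let first $p_0$ be arbitrary and $p_0+\C e\notin b\cN$. Choose adapted coordinates in which $e$ is not vertical. By homogeneity we may take $e=(1,c)$. Near $p_0$ the value $\nu$ of the indicator function on the line $p+\C e$ is constant. Put $G_k=\Lambda[(\bar a-\bar c)^{-k}]$, so that $G=G_2$. By the residue theorem, $\lambda[(\bar a-\bar c)^{-k}]$ is $-\nu$ for $k=1$, and $0$ for $k=0,2$. Writing $\bar a=(\bar a-\bar c)+\bar c$ in \eqref{eq:system}, we find
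\[
\bar X_eG_1+\partial_{\bar w}G_0=-\nu(\alpha_1+\bar c\,\alpha_2),\qquad \bar X_eG_2+\partial_{\bar w}G_1=-\nu\,\alpha_2 .
\]
Eliminating $G_1$ gives $\bar X_e^2G=\partial_{\bar w}^2G_0-\nu T$, where $G_0$ does not depend on $e$. Any two directions are nonvertical in some adapted coordinates. Hence there is a single distribution $R$ on $\C^2$ such that
\begin{equation}\label{eq:R}
\bar X_e^2\,G(\cdot,e)=R+(1-\nu)\,T
\end{equation}
wherever $p+\C e\notin b\cN$, and $R$ is supported in $\overline D$.

On the union of the free lines with direction $e$ we have $R=\bar X_e^2G(\cdot,e)$, and $G(\cdot,e)$ vanishes outside $D$. So $R$ annihilates the functions $\varphi$ of Lemma~\ref{lem:support}, and is supported in $\hK$. The claim follows from \eqref{eq:R} with $\nu=0$.
\end{proof}

From now on we consider $G$ on the open set
\[
\Omega=\bigl\{(p,e):\ p\in D\setminus\hK,\ (p+\C e)\cap K^\circ\neq\emptyset\bigr\}.
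\]

\begin{lemma}\label{lem:smooth}
After a change on a null set of points $p$, the function $G$ is smooth on $\Omega$ and satisfies $\bar X_e^2G=0$. If $L$ is a line with direction $e$ which meets $K^\circ$, then $G(p,e)\to0$ as $p\in L\cap(D\setminus\hK)$ tends to a point of $bD\cup S$.
\end{lemma}

\begin{proof}
Take $e=(1,c)$, and write $X=\partial_z+c\,\partial_w$. Since $T=0$ in $D$, we have $\bar X^2G=0$ and $\partial_cG=0$. The fields $\bar X$ and $\partial_c$ commute, so both annihilate $\bar XG$. The operator $X\bar X+\partial_{\bar c}\partial_c$ is a sum of squares of real vector fields. These span the tangent space together with their brackets, because $[\partial_c,X]=\partial_w$. By H\"ormander's theorem \cite{Ho} the operator is hypoelliptic. Applying this first to $\bar XG$ and then to $G$, we see that $G$ agrees almost everywhere with a smooth function. As both are antiholomorphic in $c$, they agree for almost every $p$ and all $c$.

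Lines near $L$ stay away from $b\cN$, so for these the form in \eqref{eq:G} is uniformly bounded. It is exact away from its pole, so we may replace $F$ by $F-f(p)$. Lemmas~\ref{lem:boundary} and~\ref{lem:length} now give uniform decay near $bD$ and near $S$, respectively. These bounds pass to the smooth representative.
\end{proof}

\subsection{The lines through an interior point}

Let $Y$ be the closure in $\C^2$ of the set of points $p$ such that $G(p,e)\neq0$ for some $(p,e)\in\Omega$. Our goal is to show that $Y$ is empty.

\begin{lemma}\label{lem:u}
For every $q\in K^\circ$ there is a continuous function $u_q$ on $\C^2$ with the following properties.
\begin{enumerate}
\item[(a)] It is smooth on $D\setminus\hK$, and there $\partial_{\bar t}\,u_q(q+te)=G(q+te,e)/\bar t^{\,3}$.
\item[(b)] It vanishes on the unbounded component of $\C^2\setminus Y$.
\item[(c)] It satisfies $|u_q(p+v)+u_q(p-v)-2u_q(p)|\leq C|v|$ for all $p$ and $v$.
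\end{enumerate}
\end{lemma}

\begin{proof}
Take $q=0$. Let $\beta$ be the $(0,1)$-form obtained by differentiating $G$ in its second variable at the radial direction,
\[
\beta(p)=-\frac12\sum_{j=1}^2\frac{\partial G}{\partial\bar e_j}(p,p)\,d\bar p_j ,
\]
with $\beta=0$ on $K$. The lines of $\overline\cN$ miss a ball about $0$, so $\beta$ is bounded. It is smooth on $D\setminus\hK$ and supported in $Y$. In adapted coordinates with origin $q$ we have, almost everywhere,
\[
\beta=\Lambda[\bar b^{-3}]\,d\bar w-\Lambda[\bar a\,\bar b^{-3}]\,d\bar z .
\]
For fixed $p$, the function $\bar b^{-3}=(\bar w-\bar a\bar z)^{-3}$ is antiholomorphic in $a$ near $\overline{\cN_p}$. Hence $\lambda[\bar b^{-3}]=\lambda[\bar a\bar b^{-3}]=0$, and \eqref{eq:system} says precisely that $\db\beta=0$.

Let $u_q$ be the convolution of $\beta$ with the Bochner--Martinelli kernel, so that $\db u_q=\beta$. It is holomorphic off $Y$ and tends to $0$ at infinity. By Liouville's theorem it vanishes on all distant lines, which gives (b). The kernel is homogeneous of degree $-3$ on $\R^4$, so its second difference with step $v$ has $L^1$ norm $O(|v|)$. This gives (c). Finally, Euler's identity for $G$ shows that $\beta(te)$, evaluated on $\bar e$, equals $G(te,e)/\bar t^{\,3}$. This is (a).
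\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

In $\C^2$ we prove the following statement, which uses only part of the tangent lines.

\begin{theorem}\label{thm:two}
Let $n=2$ and let $K$ be connected. If $f\in C(bD)$ extends holomorphically along every line in $b\cN$, then $f$ is CR on $bD\setminus\hK$.
\end{theorem}

We first isolate the obstruction, which is a fact about one complex variable. We then find sections to which it applies.

\subsection{Comparing the moment conditions}

\begin{lemma}\label{lem:one}
Let $A\subset\C$ be a bounded domain whose boundary contains an open $C^2$ arc $\gamma$, near which $A$ is one side of $\gamma$. Let $G\in C^\infty(A)$ tend to $0$ at $bA$, and assume that $B=-\partial_{\bar t}G$ is holomorphic. Let $\Delta$ be an open disc disjoint from $\overline A$. Suppose that for every $\tau\in\Delta$ there is $u\in C^\infty(A)$ such that
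\[
\partial_{\bar t}u=\frac{G}{(\bar t-\bar\tau)^3},\qquad u\to0\ \text{ and }\ uB\to0\ \text{ at }\gamma .
\]
Then $G\equiv0$.
\end{lemma}

\begin{proof}
Fix $\tau\in\Delta$ and write $s=\bar t-\bar\tau$. Direct differentiation shows that
\[
P=G+sB\qquad\text{and}\qquad M=\frac Bs-\frac G{s^2}-2u
\]
are holomorphic on $A$. They play the role of the extensions of $sB$ and $B/s$ from $\gamma$. The holomorphic function
\[
B^2-PM=\frac{G^2}{s^2}+2u\,(G+sB)
\]
tends to $0$ at $\gamma$, so it vanishes identically. In particular every zero of $P$ is a zero of $B$.

Assume that $B\not\equiv0$. The function $\sigma=\bar t+G/B$ is meromorphic on $A$ and independent of $\tau$, and $P=(\sigma-\bar\tau)B$. So, off the zeros of $B$, the function $\sigma$ omits every value $\bar\tau$ with $\tau\in\Delta$. Since $\Delta$ is open, $W=1/(\sigma-\bar\tau)$ is a bounded holomorphic function on $A$ for each $\tau\in\Delta$. It satisfies
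\begin{equation}\label{eq:W}
B\,(1-sW)=WG .
\end{equation}

Let $\phi$ be a universal covering map of $A$ by the unit disc. Both $\phi$ and $W\circ\phi$ have nontangential limits almost everywhere, and those of $\phi$ lie in $bA$. Hence $G\circ\phi$ tends to $0$ nontangentially almost everywhere. By the Luzin--Privalov theorem \cite{GM}, the nonzero holomorphic function $B\circ\phi$ cannot tend to $0$ nontangentially on a set of positive measure. So \eqref{eq:W} forces $(sW)\circ\phi$ to have the limit $1$ almost everywhere.

The bounded holomorphic function $(W\circ\phi)/(\phi-\tau)$ thus has the positive boundary values $|\phi-\tau|^{-2}$, and it is a positive constant. This means that
\[
\sigma(t)=\bar\tau+\frac{c_\tau}{t-\tau},\qquad c_\tau>0,
\]
which cannot hold for two different values of $\tau$. We conclude that $B\equiv0$. Then $G$ is holomorphic and tends to $0$ at $bA$, so $G\equiv0$.
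\end{proof}

\subsection{Choice of the sections}

\begin{lemma}\label{lem:unique}
Let $U$ be a component of $D\setminus\hK$. Then $U\subset Y$ or $U\cap Y=\emptyset$. The second alternative holds if $G$ vanishes on a nonempty open subset of $\Omega$ lying over $U$.
\end{lemma}

\begin{proof}
Let $\Omega_0$ be the interior of the zero set of $G$ in $\Omega$, and put $U_0=(D\setminus\hK)\setminus Y$. The fiber of $\Omega$ over $p$ consists of the nonzero multiples of $x-p$ with $x\in K^\circ$. It is connected, and $G$ is antiholomorphic on it. Applying the identity theorem over all points near $p$, we see that $\Omega_0$ is exactly the part of $\Omega$ lying over $U_0$.

By Lemma~\ref{lem:smooth}, $G(p+te,e)$ is real-analytic in $t$. Applying the identity theorem also on the neighboring lines, we see that $U_0$ contains every connected piece of $L\cap(D\setminus\hK)$ which it meets, provided that $L$ meets $K^\circ$.

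Every point $p\in D\setminus\hK$ is the center of a small bidisc, in suitable affine coordinates, all of whose horizontal and vertical lines meet $K^\circ$. If this bidisc meets $U_0$, it is therefore contained in $U_0$. So $U_0$ is open and closed in $D\setminus\hK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Assume that $Y\neq\emptyset$, and let $E$ be the unbounded component of $\C^2\setminus Y$. The connected set $\C^2\setminus\hK$ meets both $E$ and $Y$, so it contains a point $p_0\in bE$. By Lemma~\ref{lem:unique}, the points of $Y$ in $D\setminus\hK$ are interior points of $Y$. Hence $p_0\in bD\setminus\hK$.

Choose a neighborhood $V$ of $p_0$, disjoint from $\hK$, such that $V\cap D$ and $V\setminus\overline D$ are connected. Lemma~\ref{lem:unique} gives $V\cap D\subset Y$, and therefore $V\setminus\overline D\subset E$. Write $\delta(p)=\dist(p,bD)$. The functions $u_q$ of Lemma~\ref{lem:u} vanish on $V\setminus D$ by (b). We apply (c) to $p$, the nearest point of $bD$, and the reflection of $p$ in that point. After shrinking $V$, we get
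\begin{equation}\label{eq:usmall}
u_q(p)=O(\delta(p)),\qquad p\in V\cap D .
\end{equation}

Let $\mathcal V$ be given by Lemma~\ref{lem:good}. Parametrize $L\in\mathcal V$ by $p(t)=p(0)+te$, with $|e|=1$. Let $\gamma\subset V$ be a short arc of $L\cap bD$ around the transverse crossing, and let $A$ be the component of $L\cap(D\setminus\hK)$ adjacent to $\gamma$. Since $L\cap\hK=L\cap K$, the boundary of $A$ lies in $bD\cup S$. By Lemma~\ref{lem:smooth}, the function $G(t)=G(p(t),e)$ tends to $0$ at $bA$, and $B=-\partial_{\bar t}G$ is holomorphic on $A$.

Let $\kappa$ be a radial bump function of integral one, supported in the disc of radius $\delta(p(t))/2$ about $t$ and scaled accordingly. The mean value property gives
\[
B(t)=\int B\kappa\,dA=\int G\,\db\kappa\,dA=o\bigl(1/\delta(p(t))\bigr)\quad\text{as }t\to\gamma .
\]
Let $\Delta$ be a disc in $L\cap K^\circ$. For $\tau\in\Delta$ take $q=p(\tau)$ and $u(t)=u_q(p(t))$. By Lemma~\ref{lem:u}(a) and \eqref{eq:usmall}, all assumptions of Lemma~\ref{lem:one} are satisfied. Thus $G=0$ on $A$.

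This holds for every $L$ in the open set $\mathcal V$. So $G$ vanishes on a nonempty open subset of $\Omega$ lying over $V\cap D$. By Lemma~\ref{lem:unique}, this contradicts $V\cap D\subset Y$.

Hence $Y$ is empty. Given any point of $bD\setminus\hK$, choose $e$ so that the line through it with direction $e$ meets $K^\circ$. Then $G(\cdot,e)$ vanishes almost everywhere near that point, both inside and outside $D$. Lemma~\ref{lem:bianalytic} gives $T=0$ there.
\end{proof}

\begin{remark}\label{rem:sharp}
The lines in $b\cN$ are limits of lines missing $\hK$, so they miss the interior of $\hK$. Changing $f$ in this interior does not affect the hypothesis of Theorem~\ref{thm:two}, and in this sense its conclusion is optimal. We leave open whether, for $K\subset D$, the remaining tangent lines force $f$ to be CR on $bD\cap\hK$. The interior of $K$, which enters through Lemma~\ref{lem:u}, cannot be dispensed with. On the unit sphere, the function $z^2/\bar z$ extends along every line meeting the disc $\{z=0,\ |w|<1\}$, and it is not CR; see \cite{Gl}.
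\end{remark}

\subsection{Higher dimensions}\label{sub:higher}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=2$. Replacing $K$ by one of its components preserves the hypothesis and can only enlarge the set of free lines. The result then follows from Lemma~\ref{lem:length} and Theorem~\ref{thm:two}.

Let now $n\geq3$. The union $W$ of the free hyperplanes is open, and we fix $p_0\in bD\cap W$. The affine complex $2$-planes form a manifold of real dimension $6n-12$. A plane fails to be transverse to a $C^2$ hypersurface at $x$ only if it lies in the complex tangent space at $x$. Such planes form a $C^1$ image of a manifold of dimension $6n-13$. So almost every plane $\Pi$ is transverse to both $bD$ and $S$.

Suppose that such a plane meets $K^\circ$. Then $D\cap\Pi$ and $K\cap\Pi$ satisfy our assumptions in $\Pi\cong\C^2$, and the lines in $\Pi$ tangent to $S\cap\Pi$ are tangent to $S$. A hyperplane missing $K$ does not contain $\Pi$, so it cuts the projective closure of $\Pi$ in a line. It follows that free hyperplanes cut out free lines. By the case $n=2$, the restriction of $f$ is CR on $bD\cap\Pi\cap W$.

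The pairs of independent vectors $(e,e')$ for which $p_0+\C e+\C e'$ meets $K^\circ$ form a nonempty open set. For almost every such pair, the previous conclusion applies to almost all nearby parallel planes. By Fubini's theorem, the measures $f\,\bar X_e1_D$ and $f\,\bar X_{e'}1_D$, where $\bar X_e=\sum_j\bar e_j\partial_{\bar z_j}$, are the integrals over these planes of the corresponding measures for the sections. Therefore
\[
\db\alpha(\bar e,\bar e')=\bar X_e\bigl(f\,\bar X_{e'}1_D\bigr)-\bar X_{e'}\bigl(f\,\bar X_e1_D\bigr)=0
\]
near $p_0$. We can choose finitely many such pairs for which the bivectors $e\wedge e'$ span $\bigwedge^2\C^n$. Hence $\db\alpha=0$ near $p_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag1} M.~L. Agranovsky, Propagation of boundary CR foliations and Morera type theorems for manifolds with attached analytic discs, {\em Adv. Math.} 211 (2007), 284--326.

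\bibitem{Ag2} M.~L. Agranovsky, Parametric argument principle and its applications to CR functions and manifolds, arXiv:1401.2050.

\bibitem{AV} M.~L. Agranovsky and R.~E. Val'skii, Maximality of invariant algebras of functions, {\em Siberian Math. J.} 12 (1971), 1--7.

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, {\em Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{BTZ} L.~Baracco, A.~Tumanov and G.~Zampieri, Extremal discs and holomorphic extension from convex hypersurfaces, {\em Ark. Mat.} 45 (2007), 1--13.

\bibitem{BDL} F.~Bertrand, G.~Della Sala and B.~Lamel, A sphericity criterion for strictly pseudoconvex hypersurfaces in $\C^2$ via invariant curves, arXiv:2501.08842.

\bibitem{BQ} J.~Boman and E.~T. Quinto, Support theorems for real-analytic Radon transforms, {\em Duke Math. J.} 55 (1987), 943--948.

\bibitem{Di1} T.-C. Dinh, Conjecture de Globevnik--Stout et th\'eor\`eme de Morera pour une cha\^ine holomorphe, arXiv:math/9804079.

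\bibitem{Di2} T.-C. Dinh, Sur la caract\'erisation du bord d'une cha\^ine holomorphe dans l'espace projectif, arXiv:math/9912080.

\bibitem{GM} J.~B. Garnett and D.~E. Marshall, {\em Harmonic measure}, Cambridge University Press, 2005.

\bibitem{Gl} J.~Globevnik, Meromorphic extensions from small families of circles and holomorphic extensions from spheres, arXiv:1101.0136.

\bibitem{GS} J.~Globevnik and E.~L. Stout, Boundary Morera theorems for holomorphic functions of several complex variables, {\em Duke Math. J.} 64 (1991), 571--615.

\bibitem{He} S.~Helgason, {\em The Radon transform}, second edition, Birkh\"auser, 1999.

\bibitem{Ho} L.~H\"ormander, Hypoelliptic second order differential equations, {\em Acta Math.} 119 (1967), 147--171.

\bibitem{Ky} A.~M. Kytmanov, {\em The Bochner--Martinelli integral and its applications}, Birkh\"auser, 1995.

\bibitem{NR} A.~Nagel and W.~Rudin, Moebius-invariant function spaces on balls and spheres, {\em Duke Math. J.} 43 (1976), 841--865.

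\bibitem{St} E.~L. Stout, The boundary values of holomorphic functions of several complex variables, {\em Duke Math. J.} 44 (1977), 105--108.

\bibitem{Tu} A.~Tumanov, Testing analyticity on circles, {\em Amer. J. Math.} 129 (2007), 785--790.

\end{thebibliography}

\end{document}
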